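\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\adj}{adj}

\title{Lattice points in 3-dimensional convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We obtain the exponent $27/19$ for the lattice point discrepancy of every smooth convex body in $\R^3$ with positive curvature. The previous exponent, due to Guo, was $231/158$. The proof combines Weyl differencing in three independent directions with an average of theta sums in the space of lattices. It also applies to a solid torus in arbitrary position.
\end{abstract}
\maketitle

\section{Introduction}

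Let $\B\subset\R^3$ be a compact convex body whose boundary is $C^\infty$ and has positive Gaussian curvature everywhere. A classical question asks for the order of the lattice point discrepancy
\[
\mathcal E(R)=\#\big\{n\in\Z^3\;:\;R^{-1}n\in\B\big\}-|\B|R^3,\qquad R\ge2,
\]
where $|\B|$ is the volume. It is conjectured that $\mathcal E(R)=O(R^{1+\epsilon})$. In 1950 Hlawka \cite{Hl} proved $\mathcal E(R)=O(R^{3/2})$. Exponential sum methods lowered the exponent to $25/17$ (Kr\"atzel and Nowak \cite{KN}), then to $63/43$ (M\"uller \cite{Mu}), and in 2012 to $231/158=1.4620\dots$ (Guo \cite{Gu}).

More is known when the body has a symmetry compatible with the lattice. For the sphere, Heath-Brown's exponent $21/16$ \cite{HB} has recently been improved to $55/42$ by Bellotti and Kerr \cite{BK}. For convex bodies of revolution about a coordinate axis one has $11/8$ under a mild extra hypothesis \cite{Ch,CP}. For the solid torus, Chamizo and Raboso \cite{CR} reached $4/3$ after separating a secondary main term. All these arguments merge two or three variables into a single integer, such as $n_1^2+n_2^2$. As is pointed out in \cite[\S6]{CR}, this device is lost after an irrational linear change of variables.

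Our main result requires no symmetry.

\begin{theorem}\label{main}
For every body $\B$ as above we have
\[
\mathcal E(R)=O\big(R^{27/19+\epsilon}\big)\qquad\text{for every}\quad\epsilon>0.
\]
The same bound holds for $\#\big(\Z^3\cap(R\B+y)\big)-|\B|R^3$, uniformly in $y\in\R^3$.
\end{theorem}

Here $27/19=1.4210\dots$, and the saving over Hlawka's exponent grows from $3/79$ to $3/38$. As far as we know, the result is new even for general ellipsoids. In that case it says that Weyl's law on every flat $3$-dimensional torus has remainder $O(\lambda^{27/19+\epsilon})$, where $\lambda$ is the frequency.

The exponent is the one that would result if the exponent pair $(1/14,11/14)$ could be applied without loss in each of three variables. The obstacle is the following. Van der Corput's method ends with a stationary phase argument, which needs a differenced phase with nonsingular Hessian. M\"uller and Guo secure this by using the homogeneity of the phase and shifting along one well-chosen direction at each step. Few shifts are then available, and the gain is small.

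We difference once, over all the lattice vectors of a ball, and we do not apply stationary phase to the resulting sums. We cut them into theta sums instead. By homogeneity, the quadratic forms met along a ray are multiples of each other, so that the ray gives a unipotent orbit in the space of lattices. Ternary theta sums have square root cancellation on average along such an orbit, provided that one takes the first moment and not the second. The loss near a singular form is explicit, and it is small enough to be summed over the shifts.

Bounding theta sums through this kind of orbit is an idea of G\"otze \cite{Go}. It was combined with the inequalities of Eskin, Margulis and Mozes \cite{EMM} by Buterus, G\"otze, Hille and Margulis \cite{BGHM}, in their work on quadratic forms in at least five variables. Lemmas~\ref{weyl} and~\ref{emm} below are versions of their estimates, and we include proofs. The new point is their application to the differenced support function of an arbitrary body.

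\

The paper is organized as follows. In \S2 we express the discrepancy as an exponential sum. In \S3 we reduce such sums to a counting function, whose mean value is bounded in \S4. The exponential sum is estimated in \S5, and Theorem~\ref{main} is deduced in \S6. In \S7 we obtain the same exponent for the image of the solid torus under any real invertible matrix, a case not covered by \cite{CR}.

\

We write $e(x)=e^{2\pi ix}$ and $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. The Euclidean norm is $|\cdot|$, the operator norm is $\|\cdot\|$, the Hessian matrix is $\nabla^2$, and $\adj M$ is the adjugate of $M$. The value of $\epsilon>0$ may change from line to line. Implied constants may depend on $\epsilon$ and on the body.

\section{The use of the Poisson summation formula}

Since we allow translations, we may assume that the origin is interior to $\B$. Let $\chi$ be the characteristic function of $\B$ and let $h(\xi)=\max_{x\in\B}x\cdot\xi$ be its support function. It is smooth on $\R^3\setminus\{0\}$ and homogeneous of degree one. For $|\omega|=1$, the eigenvalues of $\nabla^2h(\omega)$ are $0$ and the two principal radii of curvature at the point with outer normal $\omega$. We use the classical formula (\cite{Hl}, \cite[Cor.~7.7.15]{Ho})
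\begin{equation}\label{fourier}
\widehat\chi(\xi)=a(\xi)e(-h(\xi))+a(-\xi)e(h(-\xi))+O(|\xi|^{-3}),
\end{equation}
where $a$ is real, smooth on $\R^3\setminus\{0\}$ and homogeneous of degree $-2$.

Fix an even function $\phi\in C_0^\infty(\R^3)$ with $\phi\ge0$ and $\int\phi=1$, supported in the unit ball. Put $\phi_\delta(x)=\delta^{-3}\phi(x/\delta)$.

\begin{proposition}\label{poisson}
Let $R$ be large, $R^{-1}\le\delta\le1$ and $y\in\R^3$. There is $R'=R+O(\delta)$ such that
\[
\#\big(\Z^3\cap(R\B+y)\big)-|\B|R^3
=2R'\,\Re\sum_{\xi\in\Z^3\setminus\{0\}}a(\xi)\widehat\phi(\delta\xi)\,e\big(R'h(\xi)+y\cdot\xi\big)+O(R^2\delta).
\]
\end{proposition}

\begin{proof}
Write $\chi_R(x)=\chi(x/R)$. If $\B$ contains the ball of radius $c$ about the origin, convexity gives
\[
\chi_{R-\delta/c}*\phi_\delta\le\chi_R\le\chi_{R+\delta/c}*\phi_\delta .
\]
By continuity, for some $R'$ with $|R'-R|\le\delta/c$ the number of lattice points equals
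\[
\sum_{n\in\Z^3}(\chi_{R'}*\phi_\delta)(n-y)=R'^3\sum_{\xi\in\Z^3}\widehat\chi(R'\xi)\widehat\phi(\delta\xi)e(-y\cdot\xi).
\]
The term $\xi=0$ is $|\B|R^3+O(R^2\delta)$. In the other terms we insert \eqref{fourier}, whose error contributes $O(\log R)$.
\end{proof}

\section{Reduction of the exponential sum to a counting problem}

With \S7 in mind, we allow saddle points and one small eigenvalue. Given $0<\kappa\le1$, we call a pair $(h,w)$ \emph{$\kappa$-admissible} if the following conditions hold.
\begin{enumerate}
\item[(i)] The function $h$ is real, smooth and homogeneous of degree one on an open cone $\mathcal C\subset\R^3\setminus\{0\}$. Each of its derivatives is $O(1)$ at the unit vectors of $\mathcal C$.
\item[(ii)] For each unit vector $\omega\in\mathcal C$, the eigenvalues of $\nabla^2h(\omega)$ are $0,g_1,g_2$ with $|g_1|\gg1$ and $|g_2|\gg\kappa$.
\item[(iii)] The function $w$ is smooth, and $w$ and each of its derivatives are $O(1)$. The points of its support have norm $\asymp1$ and lie at distance $\gg1$ from the complement of $\mathcal C$.
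\end{enumerate}
Implied constants may depend on the constants in these conditions, but never on $\kappa$. For $H\ge1$ and arbitrary $z,b\in\R^3$ we consider
\begin{equation}\label{S}
S=\sum_{n\in\Z^3+z}w(n/H)\,e\big(Rh(n)+b\cdot n\big),\qquad\text{and we put}\quad\Lambda=H^3/R.
\end{equation}

For a real symmetric $d\times d$ matrix $M$, with $d\in\{2,3\}$, and for $Q\ge1$, define
\[
Z(M,Q)=\#\big\{(k,v)\in\Z^d\times\Z^d\;:\;|k|\le Q,\ |Mk-v|\le Q^{-1}\big\}.
\]
For fixed $C$ and any $c_1,c_2\in\R^d$ we have
\begin{equation}\label{cover}
\#\big\{(k,v)\;:\;|k-c_1|\le CQ,\ |Mk-v-c_2|\le CQ^{-1}\big\}\ll Z(M,Q).
\end{equation}
Indeed, the region can be split into $O(1)$ parts so that the difference of two solutions in the same part is counted by $Z(M,Q)$.

\begin{lemma}\label{weyl}
Let $W$ be smooth and supported in the unit ball of $\R^3$, with all derivatives of order at most $4$ bounded by $O(1)$. Uniformly in $z,b\in\R^3$,
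\[
\sum_{u\in\Z^3+z}W(u/Q)\,e\big(\tfrac12u\cdot Mu+b\cdot u\big)\ll Q^{3/2}Z(M,Q)^{1/2}.
\]
\end{lemma}

\begin{proof}
Expand the squared modulus with variables $u+k$ and $u$. The phase becomes linear in $u$, and Poisson summation in $u$ gives the bound
\[
Q^3\sum_{|k|\le2Q}\ \sum_{v\in\Z^3}\big(1+Q|Mk-v|\big)^{-4}.
\]
Group the terms according to the unit cube containing $Q(Mk-v)$, and apply \eqref{cover} to each group.
\end{proof}

For $x\in\mathcal C$ and $q\in\R^3$, let $M_x(q)$ denote the derivative of $\nabla^2h$ at $x$ along the vector $q$. This symmetric matrix is linear in $q$ and homogeneous of degree $-2$ in $x$.

\begin{proposition}\label{prep}
Let $R$ be large and $1\le P\le\Lambda^{1/7}$. Put $Q_q=(\Lambda/|q|)^{1/3}$. Then
\[
|S|^2\ll\frac{H^6}{P^3}+\frac{H^3}{P^3}\sum_{\substack{q\in\Z^3\\0<|q|\le P}}Q_q^{-3/2}\int_{x\in\mathcal C,\ |x|\asymp H}Z\big(RM_x(q),Q_q\big)^{1/2}\,dx .
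\]
\end{proposition}

\begin{proof}
Let $f(n)$ be the general term of $S$. Average $S$ over the shifts by the $\asymp P^3$ lattice vectors of norm at most $P/2$. Cauchy's inequality gives
\[
|S|^2\ll\frac{H^3}{P^3}\sum_{|q|\le P}|S_q|,\qquad S_q=\sum_nf(n+q)\overline{f(n)},
\]
and $S_0\ll H^3$. Fix $q\ne0$ and write $Q=Q_q$. Since $|q|^7\le\Lambda$, we have
\[
1\le|q|\le Q\le HR^{-1/3}.
\]
With $\phi$ as in \S2,
\[
S_q=Q^{-3}\int_{\R^3}\sum_n\phi\Big(\frac{n-x}{Q}\Big)f(n+q)\overline{f(n)}\,dx.
\]
Only points $x$ within $Q$ of $H\operatorname{supp}w$ contribute. As $R$ is large, the ball of radius $2Q$ about such a point lies in $\mathcal C$, and its points have norm $\asymp H$.

Up to a constant, the phase of $f(n+q)\overline{f(n)}$ is $F(n)=R\big(h(n+q)-h(n)\big)$. For $|v|\le1$ set
\[
\Phi(v)=F(x+Qv)-F(x)-Q\nabla F(x)\cdot v-\tfrac12Q^2R\,v\cdot M_x(q)v .
\]
Then $\Phi(0)=0$, $\nabla\Phi(0)=0$, and
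\[
\nabla^2\Phi(0)\ll Q^2R|q|^2H^{-3}=|q|/Q\le1.
\]
The derivatives of $\Phi$ of order $j\ge3$ are $\ll Q^jR|q|H^{-j}=(Q/H)^{j-3}\le1$. Hence $e(\Phi)$ can be absorbed in the weight, together with the two factors coming from $w$. Lemma~\ref{weyl}, with $u=n-x$, bounds the sum over $n$ by $Q^{3/2}Z(RM_x(q),Q)^{1/2}$.
\end{proof}

\section{Mean value of the counting function}

The integral in Proposition~\ref{prep} will be estimated on each ray by the following result.

\begin{proposition}\label{mean}
Let $M$ be a real symmetric $3\times3$ matrix. Suppose that $\mu>0$, $\|M\|\le\mu$ and $Q\ge\max(1,\mu^{-1})$. Then
\[
\int_1^2Z(tM,Q)^{1/2}\,dt\ll Q^\epsilon\min\Big(\frac{\mu^3}{|\det M|},\ \frac{Q\mu^2}{\|\adj M\|}\Big)^{1/2}.
\]
\end{proposition}

Let $d\in\{2,3\}$ and let $\mathrm{SL}_2(\R)$ act on $\R^d\times\R^d=\R^d\otimes\R^2$. We use the elements
\[
a_T(x,p)=(x/T,Tp),\qquad u_s(x,p)=(x,p+sx),
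\]
which satisfy $a_Tu_s=u_{sT^2}a_T$.

Let $L$ be a lattice in $\R^{2d}$, of any covolume. If $\Delta\subset L$ is a subgroup with basis $v_1,\dots,v_i$, write $|\Delta|=|v_1\wedge\dots\wedge v_i|$, with $|\{0\}|=1$. Let $\alpha_i(L)$ be the maximum of $|\Delta|^{-1}$ over the subgroups of rank $i$, and let $\alpha(L)=\max_{0\le i\le2d}\alpha_i(L)$. We need two standard facts. First, for fixed $C>0$,
\begin{equation}\label{mink}
\alpha(L)\asymp\#\{v\in L\;:\;|v|\le C\},
\end{equation}
because both sides are $\asymp\prod_j\max(1,\lambda_j^{-1})$, where the $\lambda_j$ are the successive minima. Second, for primitive subgroups $\Delta,\Delta'$ one has \cite[Lemma~5.6]{EMM}
\begin{equation}\label{submod}
|\Delta\cap\Delta'|\,|\Delta+\Delta'|\le|\Delta|\,|\Delta'|.
\end{equation}

The proof of the next lemma follows \cite[\S5]{EMM}; see also \cite{BGHM}.

\begin{lemma}\label{emm}
Uniformly in $L$ and in $T\ge1$,
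\[
\int_0^1\alpha(a_Tu_sL)^{1/2}\,ds\ll T^\epsilon\alpha(L)^{1/2}.
\]
\end{lemma}

\begin{proof}
We first show that there is an absolute constant $C_0$ such that
\begin{equation}\label{wedge}
\int_0^1|a_Tu_sv|^{-1/2}\,ds\le C_0|v|^{-1/2}\qquad\text{for }T\ge1,\quad 0\ne v\in{\textstyle\bigwedge^i}\R^{2d}.
\end{equation}
The exterior power is a sum of irreducible representations of highest weight $k\le d\le3$. By considering the largest component of $v$, it suffices to treat one of them, and the case $k=0$ is trivial. For $k\ge1$, realize the representation on the polynomials of degree at most $k$, with
\[
(a_Tu_sp)(X)=T^kp(s+X/T^2),\qquad\|p\|=\max_{|X|\le1}|p(X)|.
\]
Suppose that $\|p\|=1$. Some Taylor coefficient of $p$ at $s\in[0,1]$ is $\gg1$, so
\[
\|a_Tu_sp\|\gg T^k\max\big(|p(s)|,T^{-2k}\big).
\]
Moreover, the set of $s\in[0,1]$ with $|p(s)|\le\lambda$ has measure $O(\lambda^{1/k})$. The integral is therefore
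\[
\ll T^{-k/2}\sum_{\substack{T^{-2k}\le\lambda\le1\\ \lambda\text{ dyadic}}}\lambda^{1/k-1/2}\ll T^{-k/2}\big(\log2T+T^{k-2}\big)\ll1.
\]
This proves \eqref{wedge}.

Now fix $T_0\ge2$ with $T_0^\epsilon\ge C_0+1$, and put $g_s=a_{T_0}u_s$. Let $K\ge1$ bound the norms of $g_s^{\pm1}$ on all the exterior powers for $0\le s\le1$. Write $f_i=\alpha_i^{1/2}$, and let $\Delta$ attain $\alpha_i(L)$. There are two cases.

Suppose that every other primitive subgroup $\Delta'$ of rank $i$ has $|\Delta'|>K^2|\Delta|$. Then $g_s\Delta$ attains $\alpha_i(g_sL)$ for all $s$, and \eqref{wedge} gives $\int_0^1f_i(g_sL)\,ds\le C_0f_i(L)$.

Otherwise \eqref{submod} gives $\alpha_i(L)^2\le K^2\alpha_{i-j}(L)\alpha_{i+j}(L)$ for some $j\ge1$. Hence $f_i(g_sL)\le K\big(f_{i-j}(L)f_{i+j}(L)\big)^{1/2}$ for all $s$.

Define
\[
f=\sum_{i=0}^{2d}\gamma^{i(2d-i)}f_i,\qquad\gamma=\frac1{7K}.
\]
Then $f\asymp\alpha^{1/2}$, and
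\[
\gamma^{i(2d-i)}(f_{i-j}f_{i+j})^{1/2}\le\gamma^{j^2}f\le\gamma f.
\]
Summing over $i$, we obtain $\int_0^1f(g_sL)\,ds\le(C_0+1)f(L)$ for every lattice $L$.

We iterate this inequality $m$ times. We have $g_{s_m}\cdots g_{s_1}=a_{T_0^m}u_{s_1+\sigma}$, where $\sigma=s_2T_0^{-2}+s_3T_0^{-4}+\cdots$ lies in $[0,1/3]$. Thus
\[
\int_{1/2}^1f(a_{T_0^m}u_sL)\,ds\le(C_0+1)^mf(L)\le T_0^{m\epsilon}f(L).
\]
Replacing $L$ by $u_{-1/2}L$ covers the interval $[0,1/2]$. Finally, any $T\ge1$ is within a bounded factor of some $T_0^m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mean}]
We first prove that a nonsingular symmetric $d\times d$ matrix $M$, with $d\in\{2,3\}$, $\|M\|\le\mu$ and $Q\ge Q_0:=\max(1,\mu^{-1})$, satisfies
\begin{equation}\label{meand}
\int_1^2Z(tM,Q)^{1/2}\,dt\ll Q^\epsilon\Big(\frac{\mu^d}{|\det M|}\Big)^{1/2}.
\end{equation}
Consider the lattices
\[
L(Q,t)=a_Qu_{t\mu}\big(\mu^{-1}M\Z^d\times\Z^d\big)=\Big\{\Big(\frac{Mk}{\mu Q},\,Q(tMk-v)\Big)\;:\;k,v\in\Z^d\Big\}.
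\]
By \eqref{mink} we have $Z(tM,Q)\ll\alpha(L(Q,t))$. Put $\tau=\mu^{-1}Q_0^{-2}\le1$. The commutation relation gives
\[
L(Q,t_0+\tau s)=a_{Q/Q_0}u_sL(Q_0,t_0).
\]
Cover $[1,2]$ by $O(1/\tau)$ intervals $[t_0,t_0+\tau]$ with $t_0\in[1,2]$. By Lemma~\ref{emm}, it is enough to show that
\[
\alpha(L(Q_0,t_0))\ll\mu^d/|\det M|.
\]

A point of $L(Q_0,t_0)$ in the unit ball satisfies
\[
|Mk|\le\max(\mu,1),\qquad|t_0Mk-v|\le\min(\mu,1).
\]
If $\mu\ge1$, then $Mk$ lies in a ball of radius $\mu$, and there are $O(1)$ choices of $v$ for each $k$. If $\mu<1$, then $|v|\le3$, and for each $v$ the vector $Mk$ again lies in a ball of radius $\mu$. Since $\|M\|\le\mu$, the matrix $M$ maps the unit cubes centred at these $k$ into a ball of radius $O(\mu)$. Comparing volumes, their number is $O(\mu^d/|\det M|)$. This proves \eqref{meand}, and the case $d=3$ is the first bound of the proposition.

For the second bound we may assume that $\adj M\ne0$. One of the six vectors $\nu=e_i$, $\nu=e_i+e_j$ $(i<j)$ satisfies
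\[
|\nu\cdot(\adj M)\nu|\gg\|\adj M\|.
\]
Choose $U\in\mathrm{GL}_3(\Z)$, from a fixed finite set, whose first two columns have cross product $\nu$. The upper left $2\times2$ block $M'$ of $U^tMU$ has determinant $\nu\cdot(\adj M)\nu$. By \eqref{cover},
\[
Z(tM,Q)\ll Z(tU^tMU,Q)\ll Q\,Z(tM',Q).
\]
In the last step we fixed the third coordinate of $k$, in $O(Q)$ ways, and used that the third coordinate of $v$ has $O(1)$ values once $k$ is known. It remains to apply \eqref{meand} to $M'$, with $\mu$ multiplied by a large constant.
\end{proof}

\section{Estimation of the exponential sum}

The estimate behind both of our theorems is the following.

\begin{proposition}\label{estimate}
Let $(h,w)$ be $\kappa$-admissible, $R\ge2$ and $1\le H\le R^{2/3}$. Uniformly in $z$ and $b$, the sum \eqref{S} satisfies
\[
S\ll R^\epsilon H^3\big(\kappa^3H^3/R\big)^{-3/14}.
\]
\end{proposition}

To apply Proposition~\ref{mean} we must know how singular $M_\omega(q)$ can be. Homogeneity provides enough information, with no hypothesis on the third derivatives of $h$.

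\begin{lemma}\label{algebra}
Let $\omega\in\mathcal C$ be a unit vector. For all $q\in\R^3$,
\begin{equation}\label{adj}
\|\adj M_\omega(q)\|\gg\kappa^2|q|^2.
\end{equation}
For $X\ge1$ and $\lambda>0$,
\begin{equation}\label{level}
\#\big\{q\in\Z^3\;:\;|q|\le X,\ |\det M_\omega(q)|\le\lambda X^3\big\}\ll(\lambda/\kappa)^{1/2}X^3+X^2.
\end{equation}
\end{lemma}

\begin{proof}
Take an orthonormal basis, with last vector $\omega$, in which $\nabla^2h(\omega)=\operatorname{diag}(g_1,g_2,0)$. Let $(x,y,r)$ be the coordinates of $q$. By homogeneity, $M_\omega(\omega)=-\nabla^2h(\omega)$. By the symmetry of third derivatives, $M_\omega(q)\omega=-\nabla^2h(\omega)q$. Therefore
\[
M_\omega(q)=\begin{pmatrix}n_{11}&n_{12}&-g_1x\\ n_{12}&n_{22}&-g_2y\\ -g_1x&-g_2y&0\end{pmatrix},
\]
where $n_{11}+g_1r$, $n_{22}+g_2r$ and $n_{12}$ are linear forms in $x,y$ with bounded coefficients.

For \eqref{adj}, take $|q|=1$ and suppose that all the $2\times2$ minors are at most $\beta^2\kappa^2$ in absolute value, where $\beta$ is small. The minors $-g_1^2x^2$ and $-g_2^2y^2$ give $x\ll\beta\kappa$ and $y\ll\beta$. Hence $|r|\asymp1$ and $|n_{11}|\asymp1$. The minor $g_1xn_{12}-g_2yn_{11}$ then gives
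\[
\kappa|y|\ll\beta^2\kappa^2+\beta\kappa(\beta\kappa+|y|),
\]
so that $y\ll\beta^2\kappa$. Consequently $n_{22}=-g_2r+O(\beta\kappa)$ and $n_{12}\ll\beta\kappa$. Thus $|n_{11}n_{22}-n_{12}^2|\gg\kappa$, which is a contradiction if $\beta$ is a small enough constant.

For \eqref{level}, expand the determinant:
\[
\det M_\omega(q)=g_1g_2(g_1x^2+g_2y^2)\,r+c(x,y),
\]
where $c$ does not depend on $r$. For fixed $y$, the set of $x$ with $|g_1x^2+g_2y^2|\le s$ has measure $O(s^{1/2})$. Integrating first in $r$ and then dyadically in $s$, we see that the set of $|q|\le1$ with $|\det M_\omega(q)|\le\lambda$ has volume
\[
\ll\int_{-1}^1\int_{-1}^1\min\Big(1,\frac{\lambda}{\kappa|g_1x^2+g_2y^2|}\Big)\,dx\,dy\ll(\lambda/\kappa)^{1/2}.
\]
The region in \eqref{level} is the dilate of this set by $X$, and it meets every line in $O(1)$ intervals. We can therefore replace the sums over the three integer coordinates by integrals, one at a time, with an error $O(X^2)$ at each step.
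\end{proof}

\begin{proof}[Proof of Proposition~\ref{estimate}]
We may assume that $R$ is large and $\kappa^3\Lambda\ge1$, since otherwise the bound is trivial. We apply Proposition~\ref{prep} with
\[
P=(\kappa^3\Lambda)^{1/7}.
\]

Write $x=s\omega$ with $|\omega|=1$, and cover the range $s\asymp H$ by $O(1)$ intervals $[s_0/\sqrt2,s_0]$. On each of them $RM_x(q)=tM$, where
\[
t=(s_0/s)^2\in[1,2],\qquad M=Rs_0^{-2}M_\omega(q).
\]
Take $\mu=CR|q|/H^2$ with $C\ge1$ a large constant. Then $\|M\|\le\mu$, and
\[
\mu Q_q=C(R|q|)^{2/3}/H\ge1.
\]
Put $D_\omega(q)=|\det M_\omega(q)|/|q|^3$. Proposition~\ref{mean} and \eqref{adj} give
\begin{equation}\label{almost}
|S|^2\ll\frac{R^\epsilon H^6}{P^3}\Big(1+\sup_\omega\sum_{0<|q|\le P}Q_q^{-3/2}\min\big(D_\omega(q)^{-1/2},\,\kappa^{-1}Q_q^{1/2}\big)\Big).
\end{equation}

Consider the terms with $X/2<|q|\le X$, where $1\le X\le P$. For them $Q_q\asymp(\Lambda/X)^{1/3}$. Let $Y=\kappa^{-1}(\Lambda/X)^{1/6}$, so that $1\le Y\le R$. By \eqref{level},
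\begin{align*}
\sum_q\min\big(D_\omega(q)^{-1/2},Y\big)&\ll X^3+\int_1^Y\#\{q:D_\omega(q)\le u^{-2}\}\,du\\
&\ll\kappa^{-1/2}X^3\log R+X^2Y .
\end{align*}
After multiplication by $(X/\Lambda)^{1/2}$, these terms contribute to the sum in \eqref{almost}
\[
\ll\Big(\frac{X^7}{\kappa\Lambda}\Big)^{1/2}\log R+\Big(\frac{X^7}{\kappa^3\Lambda}\Big)^{1/3}.
\]
By the choice of $P$, the total over $X=P,P/2,P/4,\dots$ is $O(\log R)$. Hence $S\ll R^\epsilon H^3P^{-3/2}$, as claimed.
\end{proof}

\section{End of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Proposition~\ref{poisson} with $\delta=R^{-11/19}$. Since $R'\asymp R$, we write $R$ for $R'$ when estimating the sum. Choose a smooth function $\theta$, supported in $[1/2,2]$, such that $\sum_{j\ge0}\theta(u/2^j)=1$ for $u\ge1$. For $H=2^j$ put
\[
w(x)=(1+\delta H)^{20}\,\theta(|x|)\,a(x)\,\widehat\phi(\delta Hx).
\]
As $\widehat\phi$ is a Schwartz function, the pair $(h,w)$ is $1$-admissible, uniformly in $H$ and $\delta$. The corresponding part of the discrepancy is
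\[
\ll RH^{-2}(1+\delta H)^{-20}|S|,
\]
where $S$ is the sum \eqref{S} with $z=0$ and $b=y$.

For $H\le R^{2/3}$, Proposition~\ref{estimate} bounds this by
\begin{equation}\label{block}
R^{17/14+\epsilon}H^{5/14}(1+\delta H)^{-20}.
\end{equation}
For $H\gg R^{2/3}$ we use $S\ll H^3$, and these values of $H$ contribute $O(1)$ in total. Summing over $H$, the discrepancy is
\[
\ll R^{17/14+\epsilon}\delta^{-5/14}+R^2\delta\ll R^{27/19+\epsilon}.\qedhere
\]
\end{proof}

\section{The torus in arbitrary position}

Fix $0<\rho<1$ and let $\T_\rho$ be the solid torus formed by the points at distance at most $\rho$ from the unit circle in the plane $x_3=0$. In this section $\chi_\rho$ denotes its characteristic function, and $\xi'=(\xi_1,\xi_2)$. Given $A\in\mathrm{GL}_3(\R)$, put $\Gamma=A^t\Z^3$ and
\begin{align*}
\mathcal N_A(R)&=\#\big\{n\in\Z^3\;:\;R^{-1}n\in A\T_\rho\big\},\\
\mathcal M_A(R)&=|\det A|\,R^3\sum_{\xi\in\Gamma,\ |\xi'|\le1}\widehat\chi_\rho(R\xi).
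\end{align*}
The term $\xi=0$ is the volume. The other terms form a secondary main term, due to the two circles on which the curvature vanishes. By \eqref{decay} below, the series converges absolutely and this secondary term is $O(R^{3/2})$.

\begin{theorem}\label{torus}
For every fixed $A\in\mathrm{GL}_3(\R)$,
\[
\mathcal N_A(R)=\mathcal M_A(R)+O\big(R^{27/19+\epsilon}\big)\qquad\text{for every}\quad\epsilon>0.
\]
\end{theorem}

\begin{proof}
Let $R$ be large and $\delta=R^{-11/19}$. The torus is not star-shaped, so in the smoothing argument of \S2 we vary $\rho$ instead of $R$. We find $\varrho$ with $|\varrho-\rho|\le\delta/R$ such that
\begin{equation}\label{poissonT}
\mathcal N_A(R)=|\det A|\,R^3\sum_{\xi\in\Gamma}\widehat\chi_\varrho(R\xi)\,\widehat\phi(\delta\xi).
\end{equation}

As in \cite[\S2]{CR}, cylindrical coordinates give
\[
\widehat\chi_\varrho(\xi)=2\pi\iint_{(r-1)^2+z^2\le\varrho^2}rJ_0(2\pi r|\xi'|)\,e(-z\xi_3)\,dr\,dz .
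\]
For $\sigma\ge1$, on this disc we have
\[
rJ_0(2\pi r\sigma)=\sigma^{-1/2}\sum_\pm e(\pm r\sigma)\big(c_\pm r^{1/2}+O(\sigma^{-1})\big),
\]
where the error terms keep their size when differentiated in $r$. For $\sigma\le1$ the left side has bounded derivatives. We now use the usual stationary phase formulas for a smooth density on a disc and on its boundary circle. They give, for all $\xi$,
\begin{equation}\label{decay}
\widehat\chi_\varrho(\xi)\ll(1+|\xi'|)^{-1/2}(1+|\xi|)^{-3/2},\qquad\partial_\varrho\widehat\chi_\varrho(\xi)\ll(1+|\xi|)^{-1/2},
\end{equation}
and, for $|\xi'|\ge1$,
\begin{equation}\label{asymT}
\widehat\chi_\varrho(\xi)=\frac{1}{|\xi'|^{1/2}|\xi|^{3/2}}\Big(\sum_{\pm,\pm}b_{\pm\pm}\Big(\frac{|\xi'|}{|\xi|}\Big)e\big(\pm|\xi'|\pm\varrho|\xi|\big)+O\big(|\xi'|^{-1}\big)\Big).
\end{equation}
Here each $b_{\pm\pm}(u)$ is a bounded multiple of $(1+\varrho u)^{1/2}$ or of $(1-\varrho u)^{1/2}$.

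The tube $|\xi'|\le1$ contains $O(H)$ points of $\Gamma$ with $|\xi|\le H$, for $H\ge1$. By \eqref{decay}, its contribution to \eqref{poissonT} differs from $\mathcal M_A(R)$ by
\[
\ll R^2\delta+R^{3/2}\sum_{\xi\ne0,\ |\xi'|\le1}|\xi|^{-3/2}\min(1,\delta|\xi|)\ll R^2\delta+R^{3/2}\delta^{1/2},
\]
which is acceptable.

Outside the tube we insert \eqref{asymT}, whose error term contributes $O(\log R)$. We then introduce the factors $\theta(|\xi|/H)\,\theta(|\xi'|/V)$, with $H,V$ dyadic and $V\le4H$. The additional terms with $1/2\le|\xi'|\le1$ that this creates contribute $O(R)$. The range $H>R^{2/3}/4$ is negligible, as in \S6.

Put $\eta=V/H$ and $\zeta=(\xi',\eta\xi_3)$, so that $\zeta$ runs over the lattice $\Gamma_\eta=\operatorname{diag}(1,1,\eta)\Gamma$. Up to conjugation, each remaining piece is bounded by a constant times
\begin{equation}\label{piece}
RV^{-1/2}H^{-3/2}(1+\delta H)^{-20}\Big|\sum_{\zeta\in\Gamma_\eta}w(\zeta/V)\,e\big(Rh(\zeta)\big)\Big|,
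\end{equation}
where
\[
h(\zeta)=\pm|\zeta'|+\varrho\sqrt{|\zeta'|^2+\zeta_3^2/\eta^2}.
\]
The weight $w$ has bounded derivatives, and on its support $|x'|\asymp1$ and $x_3\ll1$.

If $\eta\gg1$, the derivatives of $h$ are bounded near that support. If $\eta$ is small, then $|x_3|\asymp1$ on the support, and we treat the two signs of $\zeta_3$ separately. For $\zeta_3>0$,
\[
h(\zeta)=\frac{\varrho\zeta_3}{\eta}\pm|\zeta'|+\frac{\varrho\eta|\zeta'|^2}{\zeta_3+\sqrt{\zeta_3^2+\eta^2|\zeta'|^2}}.
\]
We move the first term into the linear part of the phase. What is left has uniformly bounded derivatives. The case $\zeta_3<0$ is symmetric.

In cylindrical coordinates, the nonzero eigenvalues of $\nabla^2h(\zeta)$ are found to be
\[
\frac1{|\zeta'|}\Big(\pm1+\varrho\frac{|\xi'|}{|\xi|}\Big)\qquad\text{and}\qquad\frac{\varrho|\zeta|^2}{\eta^2|\xi|^3}.
\]
Since $\rho<1$, for $|\zeta|=1$ their absolute values are $\asymp1$ and $\asymp\eta$ respectively. So we have a $\kappa$-admissible pair with $\kappa\asymp\eta$.

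The lattice $\Gamma_\eta$ has covolume $\asymp\eta$, and its successive minima are $O(1)$. Multiply the vectors of a reduced basis by integers so that their lengths become $\asymp1$. This gives a sublattice $B\Z^3$ of index $\asymp\eta^{-1}$ with $\|B\|,\|B^{-1}\|\ll1$. Composition with $B$ preserves admissibility, so Proposition~\ref{estimate} applies on each coset. The sum in \eqref{piece} is therefore
\[
\ll R^\epsilon\eta^{-1}V^3\big(\eta^3V^3/R\big)^{-3/14}.
\]
Substituting $V=\eta H$, we find that \eqref{piece} is at most a constant times $\eta^{3/14}$ times \eqref{block}. The sum over $V$ and $H$ is $O(R^{27/19+\epsilon})$.
\end{proof}

The size of the secondary term depends on the position of the axis. Suppose first that $\Gamma$ has a nonzero point on the axis. Then its horizontal projection is discrete, and by \eqref{decay} the terms with $0<|\xi'|\le1$ contribute $O(R)$. The terms on the axis give a series of Bessel functions, as in \cite{CR}. For rational $A$ the exponent $4/3$ of that paper remains better than ours.

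Suppose instead that $|\xi'|\gg|\xi|^{-6}$ for all nonzero $\xi\in\Gamma$. By \eqref{decay}, the secondary term is
\[
\ll R^{3/2}\sum_{H\text{ dyadic}}H^{-1/2}\min\big(1,R^{-1/2}H^3\big)\ll R^{17/12}.
\]
Since $17/12<27/19$, Theorem~\ref{torus} then holds with the volume as the only main term.

\end{document}
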